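\documentclass[12pt,oneside]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[]{Monge--Amp\`ere potentials in semipositive classes: failure of H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that solutions of complex Monge--Amp\`ere equations with $L^p$ density in a semipositive and big class need not be H\"older continuous. This answers a question of Eyssidieux, Guedj and Zeriahi. On a family of threefolds we find, by doubling the variables, the optimal modulus of continuity: it is logarithmic and depends on the Diophantine type of the class. As an application of the method we obtain an estimate on cones over abelian varieties.
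\end{abstract}

\maketitle

\section{Introduction and main result}

Let $X$ be a compact K\"ahler manifold of dimension $n$, and let $\theta$ be a smooth closed $(1,1)$-form which is semipositive and big, that is $\theta\geq0$ and $\int_X\theta^n>0$. We consider the equation
\begin{equation}\label{MA}
(\theta+dd^cu)^n=f\,dV,\qquad 0\leq f\in L^p(X),\quad p>1,
\end{equation}
where $\int_Xf\,dV=\int_X\theta^n$. By a solution we mean a bounded $\theta$-plurisubharmonic ($\theta$-psh) function satisfying \eqref{MA} in the sense of Bedford and Taylor. It exists and is unique up to an additive constant \cite{EGZ,BEGZ}.

When $\theta$ is a K\"ahler form, Ko\l odziej \cite{K} proved that $u$ is H\"older continuous. An exponent depending only on $n$ and $p$ was found in \cite{DDGHKZ}, and the supremum of the admissible exponents was recently identified in \cite{Opt}.

Much less is known when $\theta$ degenerates. The solution is H\"older continuous on compact subsets of the ample locus (see \cite{DDGHKZ}, and \cite{Da} for Hermitian manifolds). Near the complement of that locus there are results for forms coming from singular varieties: continuity at isolated singularities \cite{GGZ}, logarithmic moduli in certain semiample classes \cite{DV}, and H\"older continuity for smoothable K\"ahler--Einstein varieties \cite{GKSS}. The general problem is recorded in the list \cite[Section 3.2]{DGZ}, where it is attributed to Eyssidieux, Guedj and Zeriahi:
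\begin{center}
\emph{if $\theta$ is semipositive and big, is the solution of \eqref{MA} H\"older continuous on $X$?}
\end{center}
In this paper we show that the answer is negative in every dimension $n\geq3$. For a family of examples we also determine what replaces H\"older continuity.

\smallskip

The manifolds we use are ruled. Let $Y$ be a projective manifold of dimension $n-1$ with a smooth closed $(1,1)$-form $\vartheta\geq0$. Let $L\to Y$ be a Hermitian line bundle with curvature $-\omega_0$, where $\omega_0$ is K\"ahler. Let $X=\PP(L\oplus\mathcal O)$ be obtained by adding a point at infinity to each fiber of $L$. We write $E$ for the zero section, which we identify with $Y$, and $E_\infty$ for the section at infinity. For $v\in L$ set
\begin{equation}\label{theta}
\tau=\log|v|^2,\qquad F=\log(1+e^\tau),\qquad \theta=\vartheta+dd^cF .
\end{equation}
On $X^*=X\setminus(E\cup E_\infty)$ we have $dd^c\tau=\omega_0$ and
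$$
dd^cF=\frac{e^\tau}{1+e^\tau}\,\omega_0+\frac{e^\tau}{(1+e^\tau)^2}\,\frac{i}{2\pi}\partial\tau\wedge\bar\partial\tau .
$$
This form extends smoothly to $X$ as a curvature form of $\mathcal O(E_\infty)$. It is positive definite on $X\setminus E$ and along the fibers, and its restriction to $E$ vanishes. So $\theta$ is semipositive and big, and $\theta|_E=\vartheta$.

Our main example is
\begin{equation}\label{example}
Y=\C^2/\Z[i]^2,\qquad \omega_0=dd^c\big(\pi|z|^2\big),\qquad \vartheta=dd^c\big(\pi|z_1-az_2|^2\big),
\end{equation}
where $a$ is an irrational real number. For $\kappa\geq1$, large $t$ and small $r$ we put
$$
\Psi_\kappa(t)=\frac{(\log t)^{1+1/\kappa}}{t^{1/\kappa}},\qquad \varpi_\kappa(r)=\Psi_\kappa\Big(\log\frac1r\Big).
$$

\begin{theorem}\label{th1}
Let $(X,\theta)$ be the threefold given by \eqref{theta} and \eqref{example}. Let $1<p<\infty$ and $\kappa\geq1$.
\begin{enumerate}
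\item[(i)] Every solution $u$ of \eqref{MA} is continuous. If $\inf_{q\geq1}q^\kappa\|qa\|>0$, then there is a constant $C$ such that, for $d(x,y)$ small,
$$
|u(x)-u(y)|\leq C\,\varpi_\kappa\big(d(x,y)\big).
$$
\item[(ii)] If $\liminf_{q\to\infty}q^\kappa\|qa\|<\infty$, then there is $f\in L^p(X)$ whose solution satisfies
$$
\limsup_{d(x,y)\to0}\frac{|u(x)-u(y)|}{\varpi_\kappa(d(x,y))}>0 .
$$
\end{enumerate}
\end{theorem}

By Dirichlet's theorem, (ii) applies with $\kappa=1$ to every irrational $a$. Hence H\"older continuity always fails in this family. For $a=\sqrt2$ both parts apply with $\kappa=1$, and the optimal modulus is exactly
$$
\frac{(\log\log 1/r)^2}{\log 1/r}.
$$

The doubling of variables in the estimate follows the work of Birindelli, Galise and Sire \cite{BGS} on degenerate nonlocal Isaacs operators, itself based on the Ishii--Lions method \cite{IL}. They double the variables and use the freedom to choose a direction in the operator. The gain comes from the direction joining the two points, and the outcome is decided by the logarithm, which is the limit of their barriers $|x-y|^\alpha$ as $\alpha\to0$.

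Plurisubharmonicity is also a condition along every complex direction, and one step of our proof resembles theirs. We compare the values of $u$ at two points near $E$ by means of a logarithmic barrier on a complex line joining them. There are many such lines, one for each element of a lattice. The cost of a line is its $\vartheta$-length, and the cheap lines are long. This is how the arithmetic of $a$ enters. The examples in (ii) show that the resulting estimate is sharp.

Two further ingredients are borrowed. Combining a regularization by automorphisms with a stability estimate goes back to \cite{EGZ}; here the automorphisms exist only on a covering space. Subsolutions that are affine in $\tau$ are familiar from the Legendre transform of envelopes, see \cite{RWN}.

\medskip

The class in Theorem \ref{th1} is irrational, but this is not the cause of the phenomenon. It also occurs for line bundles and bounded densities, and then no modulus of continuity survives.

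\begin{theorem}\label{th2}
Let $n\geq3$ and let $\varpi$ be a continuous increasing function on $[0,\infty)$ with $\varpi(0)=0$. There exist a projective manifold $X$ of dimension $n$, a big line bundle on $X$ with a smooth semipositive curvature form $\theta$, and $f\in L^\infty(X)$, such that the solution of \eqref{MA} satisfies
$$
\sup_{x\neq y}\frac{|u(x)-u(y)|}{\varpi(d(x,y))}=\infty .
$$
\end{theorem}

The classes in our counterexamples are not semiample, and the densities are not smooth positive functions. So we do not decide the question under either of these additional assumptions, nor for $n=2$. In particular the examples say nothing against H\"older continuity of singular K\"ahler--Einstein potentials.

\medskip

The proof of Theorem \ref{th1} does give a positive result in a semiample case. If $Y$ is an abelian variety and $\vartheta=0$, then $X$ resolves the projective cone over $Y$, whose vertex is log canonical but not log terminal. There we obtain a modulus smaller than every power of $1/\log(1/r)$.

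\begin{theorem}\label{th3}
Let $Y$ be an abelian variety, let $\omega_0$ be translation invariant and let $\vartheta=0$. For every solution $u$ of \eqref{MA} there are $C,c>0$ such that, for $d(x,y)$ small,
$$
|u(x)-u(y)|\leq C\exp\Big(-c\sqrt{\log\big(1/d(x,y)\big)}\Big).
$$
\end{theorem}

\bigskip
\noindent
\textbf{Notations.} We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The distance $d$ and the volume form $dV$ come from a fixed K\"ahler metric on $X$. Functions and forms on $Y$ are pulled back to $X$ without change of notation.\\
We write $z\cdot\bar h=\sum_jz_j\bar h_j$, and $\|s\|$ is the distance from a real number $s$ to $\Z$.\\
The letters $C,c$ denote positive constants which may depend on the geometric data and on $u$.\\
Given a $\theta$-psh function $u$ we set
$$
U=u+F,
$$
so that $\vartheta+dd^cU\geq0$ on $X\setminus E_\infty$. Conversely, if $W$ is $\vartheta$-psh on $X^*$ and $W-F$ is bounded above, then $W-F$ extends to a $\theta$-psh function on $X$.

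\section{Preliminaries}

This section contains four lemmas. We first recall two known facts about a solution $u$ of \eqref{MA}, valid for any semipositive and big form $\theta$.
\begin{enumerate}
\item[(S)] \emph{Stability} (\cite[Section 3]{EGZ}, \cite[Section 5]{GZ12}). There is $\nu\in(0,1)$, and for every $B>0$ there is $C$, such that
$$
\sup_X(\psi-u)\leq C\|\psi-u\|_{L^1(X)}^\nu
$$
for all $\theta$-psh functions $\psi$ with $u\leq\psi\leq B$.
\item[(H)] \emph{Interior regularity} (\cite[Theorem D]{DDGHKZ}). The function $u$ is H\"older continuous on compact subsets of the ample locus of $\theta$.
\end{enumerate}
For the form \eqref{theta}, fact (H) applies on $X\setminus E$. Indeed
$$
\theta+\tfrac12dd^c(\tau-F)=\vartheta+\tfrac12(dd^cF+\omega_0)+\tfrac12[E]
$$
is a K\"ahler current which is smooth outside $E$.

We call a nonempty compact set $K\subset Y$ \emph{minimal} if each of its points lies on a holomorphic curve $\gamma:\C\to Y$ such that $\gamma^*\vartheta=0$ and $\gamma(\C)$ is a dense subset of $K$. In \eqref{example} the whole of $Y$ is minimal, because the line $\{z_1=az_2\}$ has dense image.

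\begin{lemma}\label{liouville}
A bounded $\theta$-psh function is constant on every minimal set $K\subset E$.
\end{lemma}
\begin{proof}
Let $x,y\in K$ and let $\gamma$ be a curve through $x$ as above. The function $u\circ\gamma$ is bounded and subharmonic on $\C$, hence equal to $u(x)$. Since $\gamma(\C)$ accumulates at $y$ and $u$ is upper semicontinuous, $u(y)\geq u(x)$. Now exchange $x$ and $y$.
\end{proof}

In the rest of this section and in the next one we work in the \emph{flat case}:
$$
Y=\C^{n-1}/\Lambda,\qquad \omega_0=dd^c\big(\pi|z|^2\big),\qquad\vartheta=dd^c\big(\pi Q(z)\big),
$$
where $Q$ is a nonnegative Hermitian form. After a linear change of coordinates this covers Theorems \ref{th1} and \ref{th3}. We fix $R_0\geq1$ such that every point of $Y$ has a representative of norm at most $R_0$.

The pull-back of $L$ to $\C^{n-1}$ has a holomorphic frame $\mathbf e$ with $|\mathbf e|^2=e^{\pi|z|^2}$. Writing $v=e^w\mathbf e$ we get a holomorphic covering
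$$
P:\C^{n-1}\times\C\to X^*,\qquad \tau\circ P=2\re w+\pi|z|^2 .
$$
The holomorphic maps
$$
g_{h,s}(z,w)=\Big(z+h,\ w-\pi z\cdot\bar h-\frac\pi2|h|^2+s\Big),\qquad (h,s)\in\C^{n-1}\times\C,
$$
form a group $G$, with $g_{h,s}^{-1}=g_{-h,-s}$, which acts simply transitively on $\C^n$. They preserve $\vartheta$ and the Lebesgue measure, and they add $2\re s$ to $\tau$. A deck transformation of $P$ has the form $(z+h,w+\phi(z))$ with $\phi$ holomorphic, and it preserves $\tau$. It therefore belongs to $G$.

For $x\in X^*$ choose $g\in G$ with $P(g(0))=x$. The covering $P_x=P\circ g$ does not depend on this choice. We define
$$
x*(h,\sigma)=P_x\big(g_{h,\sigma}(0)\big)=P_x\Big(h,\ \sigma-\frac\pi2|h|^2\Big).
$$
We think of $h$ and $\sigma$ as the horizontal and vertical displacements from $x$.

\begin{lemma}\label{geometry}
Let $x=P(z,w)$.
\begin{enumerate}
\item[(a)] With $s=\sigma+2\pi i\im(z\cdot\bar h)$,
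$$
x*(h,\sigma)=P\Big(z+h,\ w+\sigma-\pi h\cdot\bar z-\frac\pi2|h|^2\Big)=P\big(g_{h,s}(z,w)\big).
$$
\item[(b)] If $y=x*(h,\sigma)$, then $\tau(y)=\tau(x)+2\re\sigma$ and $x=y*(-h,-\sigma)$.
\item[(c)] If $y\in X^*$ and $z+h$ represents the projection of $y$ to $Y$, then $y=x*(h,\sigma)$ for some $\sigma$ with $|\im\sigma|\leq\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element of $G$ sending $0$ to $(z,w)$ is $g_{z,\,w+\pi|z|^2/2}$. Applying it to $(h,\sigma-\frac\pi2|h|^2)$ gives the first equality in (a). The second follows from $z\cdot\bar h-h\cdot\bar z=2i\im(z\cdot\bar h)$. Part (b) follows from the properties of $G$ listed above. Part (c) follows from (a), because $P$ is $2\pi i$-periodic in $w$.
\end{proof}

\begin{lemma}\label{L1}
Let $u$ be a bounded $\theta$-psh function. For $0<b\leq1$ and $x\in X^*$ set
$$
U^b(x)=\sup\big\{U(x*(h,\sigma)):\ |h|\leq b,\ |\sigma|\leq b\big\}.
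$$
Then $\int_{X^*}(U^b-U)\,dV\leq C\sqrt b$.
\end{lemma}
\begin{proof}
Fix $x_0\in X^*$. By Lemma \ref{geometry} there is a ball $\mathcal B\subset\C^n$, independent of $x_0$, whose image under $P_{x_0}$ contains $\{|\tau-\tau(x_0)|\leq1\}$. The function
$$
W=U\circ P_{x_0}+\pi Q(z)-U(x_0)
$$
is psh on $\C^n$. Since $F$ is a $1$-Lipschitz function of $\tau$, $W$ is bounded on each ball independently of $x_0$.

Let $W_r$ be the mean of $W$ over balls of radius $r=\sqrt b$. If $\zeta\in\mathcal B$ and $|h|,|\sigma|\leq b$, then $P_{x_0}(\zeta)*(h,\sigma)=P_{x_0}(\zeta')$ with $|\zeta'-\zeta|\leq Cb$. Moreover
$$
W(\zeta')\leq W_r(\zeta')\leq W_r(\zeta)+Cb/r .
$$
By Fubini's theorem, only the $r$-neighborhood of $\partial\mathcal B$ contributes to $\int_{\mathcal B}(W_r-W)$, so this integral is at most $Cr$. Hence
$$
\int_{\mathcal B}(U^b-U)\circ P_{x_0}\leq C\sqrt b .
$$
On $\mathcal B$ the density of $P_{x_0}^*dV$ is at most $Ce^{-|\tau(x_0)|}$. We conclude by summing over points $x_0$ with $\tau(x_0)\in\Z$, one for each integer.
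\end{proof}

For $R\geq R_0$, the cost of joining two points of $Y$ by a segment of length at most $R$ is measured by
$$
D(R)=\sup_{z\in\C^{n-1}}\ \min\big\{Q(h):\ h\in z+\Lambda,\ |h|\leq R\big\}.
$$

\begin{lemma}\label{dioph}
In \eqref{example}, suppose that $\|qa\|\geq cq^{-\kappa}$ for all $q\geq1$. Then $D(R)\leq CR^{-2/\kappa}$ for large $R$.
\end{lemma}
\begin{proof}
Let $N\geq1$. By Dirichlet's theorem there are coprime integers $q,m$ with $1\leq q\leq N$ and $|qa-m|\leq1/N$. The assumption gives $q\geq(cN)^{1/\kappa}$.

For $0\leq j<q$ we have $|ja-jm/q|\leq1/q$. So the numbers $ja$, $0\le j<q$, are $2/q$-dense modulo $1$. Given $(x_1,x_2)\in[0,1)^2$ we can thus find integers $k$ and $0\leq j<q$ with
$$
|x_1+k-a(x_2+j)|\leq 2/q .
$$
The vector $(x_1+k,x_2+j)$ has length at most $CN$. Applying this to the real and imaginary parts of $z$ gives $D(CN)\leq 8q^{-2}\leq C'N^{-2/\kappa}$.
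\end{proof}

\section{Proof of the regularity}

Throughout this section we are in the flat case and $u$ is a solution of \eqref{MA}. The first step is an estimate at small scales, obtained by doubling the variables. What matters is that its constant grows only like $|\tau|$ near $E$.

\begin{proposition}\label{doubling}
There are $\beta\in(0,1)$ and $C$ such that, if $x\in X^*$ and $|h|,|\sigma|\leq\delta\leq1$, then
$$
\big|U(x*(h,\sigma))-U(x)\big|\leq C\big(\delta^\beta+\delta|\tau(x)|\big).
$$
In particular $U$ is continuous on $X^*$.
\end{proposition}
\begin{proof}
We always have
\begin{equation}\label{trivial}
|U(x*(h,\sigma))-U(x)|\leq\osc_Xu+2|\sigma|,
\end{equation}
so we may assume that $\delta$ is small. Set
$$
V(x)=\sup\Big\{U(x*(h,\sigma))-\frac{|\sigma|^2}{\delta}:\ |h|\leq\delta,\ \sigma\in\C\Big\}.
$$
By \eqref{trivial} the supremum can be restricted to $|\sigma|\leq C\sqrt\delta$. Hence $V$ is upper semicontinuous, $V-F$ is bounded, and
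\begin{equation}\label{VU}
U\leq V\leq U^{C\sqrt\delta}.
\end{equation}

As the first point varies, we let the second one follow it by an element of $G$. By Lemma \ref{geometry}(a),
$$
V\circ P=\sup_{|h|\leq\delta,\ s\in\C}\Big\{U\circ P\circ g_{h,s}-\frac1\delta\big|s-2\pi i\im(z\cdot\bar h)\big|^2\Big\}.
$$
Each $U\circ P\circ g_{h,s}$ is $\vartheta$-psh, and
$$
dd^c\big|s-2\pi i\im(z\cdot\bar h)\big|^2=2\pi^2\,dd^c|z\cdot\bar h|^2\leq2\pi|h|^2\omega_0 .
$$
Therefore $\vartheta+\lambda\omega_0+dd^cV\geq0$ on $X^*$, with $\lambda=2\pi\delta$.

We remove the loss $\lambda\omega_0$ by setting
$$
W=\frac{V+\lambda\tau}{1+\lambda}.
$$
Since $dd^c\tau=\omega_0$ and $\vartheta\geq0$, the function $W$ is $\vartheta$-psh. Since $\tau\leq F$, the function $W-F$ is bounded above, uniformly in $\delta$. So $\psi=\max\{W-F,u\}$ extends to a $\theta$-psh function on $X$. We have
\begin{equation}\label{WU}
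(1+\lambda)(W-U)=V-U+\lambda(\tau-U),\qquad -C-|\tau|\leq\tau-U\leq C.
\end{equation}
From \eqref{VU}, \eqref{WU} and Lemma \ref{L1} we get $\|\psi-u\|_{L^1}\leq C\delta^{1/4}$. Then (S) gives $W-U\leq C\delta^{\nu/4}$, and \eqref{WU} gives
$$
V-U\leq C\big(\delta^{\nu/4}+\delta|\tau|\big).
$$
If $|h|,|\sigma|\leq\delta$, then $U(x*(h,\sigma))\leq V(x)+\delta$. This proves one inequality, with $\beta=\nu/4$. The other follows by exchanging the two points, using Lemma \ref{geometry}(b).
\end{proof}

We next compare two distant points on the same level of $\tau$. Here only the direction joining them is used.

\begin{proposition}\label{direction}
Let $\tau(x)=-t\leq-1$ and $y=x*(h,\sigma)$, where $|h|\leq R$ and $\sigma\in i[-\pi,\pi]$. Put $T=40(1+R^2)$ and
$$
\gamma(\zeta)=P_x\Big(\zeta h,\ \zeta\big(\sigma-\frac\pi2|h|^2\big)\Big),\qquad\zeta\in\C .
$$
Then $\tau\circ\gamma\leq-t+T$ for $|\zeta|\leq e$. Moreover, for every $\ell\geq\log T$,
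\begin{equation}\label{key}
U(y)-U(x)\leq\ell\Big(\max_{|\zeta|=e}U\circ\gamma-U(y)\Big)+C\big(\ell\,Q(h)+\mathcal E\big),
\end{equation}
where $\mathcal E=(Te^{-\ell})^\beta+tTe^{-\ell}$.
\end{proposition}
\begin{proof}
The curve $\gamma$ is holomorphic, with $\gamma(0)=x$ and $\gamma(1)=y$. We can write
$$
\gamma(\zeta)=x*\big(\zeta h,\sigma(\zeta)\big),\qquad\sigma(\zeta)=\zeta\sigma+\frac\pi2|h|^2\big(|\zeta|^2-\zeta\big).
$$
For $|\zeta|\leq e$ we have $|\sigma(\zeta)|\leq6(1+R^2)|\zeta|$. This gives the bound on $\tau\circ\gamma$. By Proposition \ref{doubling} with $\delta=Te^{-\ell}$, it also gives
$$
U\circ\gamma\leq U(x)+C\mathcal E\qquad\text{on }|\zeta|=e^{-\ell}.
$$

The function $S(\zeta)=U(\gamma(\zeta))+\pi Q(h)|\zeta|^2$ is subharmonic on $\C$. We compare it with a barrier which is affine in $\log|\zeta|$ on the annulus $e^{-\ell}\leq|\zeta|\leq e$. At $\zeta=1$ this yields Hadamard's inequality
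$$
(1+\ell)S(1)\leq\max_{|\zeta|=e^{-\ell}}S+\ell\max_{|\zeta|=e}S .
$$
Hence
$$
(1+\ell)U(y)\leq U(x)+C\mathcal E+\ell\Big(\max_{|\zeta|=e}U\circ\gamma+\pi e^2Q(h)\Big),
$$
which is \eqref{key}.
\end{proof}

Inequality \eqref{key} leads to a decay estimate for
$$
\Omega(t)=\osc_{\{\tau\leq-t\}}U,
$$
where the set $\{\tau\leq-t\}$ includes $E$.

\begin{proposition}\label{decay}
Let $R\geq R_0$, $T=40(1+R^2)$, $\ell\geq\log T$ and $t\geq8\ell T$. Then, with $\mathcal E$ as above,
\begin{equation}\label{rec}
\Omega(t)\leq\frac14\,\Omega(t-4\ell T)+C\big(\ell D(R)+\mathcal E+e^{-\nu t}\big).
\end{equation}
\end{proposition}
\begin{proof}
Let $M(t)=\max_{\{\tau=-t\}}U$. The function $U$ is subharmonic on each fiber of $L$. Hence $M$ is convex and nonincreasing, and $M(t)=\max_{\{\tau\leq-t\}}U$. By convexity,
\begin{equation}\label{convex}
\ell\big(M(t-T)-M(t)\big)\leq\frac14\big(M(t-4\ell T)-M(t)\big)\leq\frac14\Omega(t-4\ell T).
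\end{equation}

Let $x$ and $y$ be a minimum point and a maximum point of $U$ on $\{\tau=-t\}$. By Lemma \ref{geometry} we can write $y=x*(h,\sigma)$ with $|h|\leq R$, $Q(h)\leq D(R)$ and $\sigma\in i[-\pi,\pi]$. Then \eqref{key} and \eqref{convex} give
\begin{equation}\label{level}
M(t)-U(x)\leq\frac14\Omega(t-4\ell T)+C\big(\ell D(R)+\mathcal E\big).
\end{equation}

It remains to bound $U$ from below on $\{\tau\leq-t\}$. Let $b<U(x)$. Define $W=\max\{U,b\}$ on $\{\tau<-t\}$ and $W=U$ elsewhere. By continuity $W=U$ near $\{\tau=-t\}$. Constants are $\vartheta$-psh, so $\psi=W-F$ is $\theta$-psh. The difference $\psi-u$ is nonnegative, uniformly bounded, and supported in a set of volume at most $Ce^{-t}$. By (S), and letting $b\to U(x)$,
$$
U\geq U(x)-Ce^{-\nu t}\qquad\text{on }\{\tau\leq-t\}.
$$
Together with \eqref{level}, this proves \eqref{rec}.
\end{proof}

\begin{proposition}\label{global}
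There is $\beta'>0$ such that, if $r=d(x,y)$ is small, then
$$
|u(x)-u(y)|\leq\Omega\Big(\frac13\log\frac1r\Big)+Cr^{\beta'}.
$$
\end{proposition}
\begin{proof}
Write $|v(x)|=e^{\tau(x)/2}$. If $|v(x)|\leq r^{1/4}$, then $|v(y)|\leq Cr^{1/4}$. Both points lie in $\{\tau\leq-\frac13\log\frac1r\}$, and $0\leq F\leq Cr^{1/2}$ at both of them. The claim follows.

If $r^{1/4}\leq|v(x)|\leq1$, we use Lemma \ref{geometry}(a) with a lift of $x$ such that $|z|\leq R_0$. It gives $y=x*(h,\sigma)$ with $|h|\leq Cr$ and $|\sigma|\leq Cr/|v(x)|\leq Cr^{3/4}$. Since $|\tau(x)|\leq\log(1/r)$, we conclude by Proposition \ref{doubling}.

If $|v(x)|\geq1$ we apply (H).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(i)]
Fix $N\geq3$ with $(N-1)\beta\geq1$. For large $t$ take $\ell=N\log t$. Then $\mathcal E\leq2/t$ whenever $T\leq t$.

We first prove continuity. By Proposition \ref{global} it suffices to show that $\Omega(t)\to0$. By Lemma \ref{liouville}, $U$ equals a constant $c_0$ on $E$. By upper semicontinuity and compactness, $\max_{\{\tau\leq-t\}}U\to c_0$.

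For the lower bound let $\tau(x)=-t$. Let $M_x(t')$ be the maximum of $U$ on the circle $\{\tau=-t'\}$ in the fiber through $x$. This function is convex, nonincreasing and at least $c_0$, and $M_x(0)\leq C$. Hence $M_x(t-40)-M_x(t)\leq C/t$. We apply \eqref{key} with $h=0$, $R=0$ and $y$ a point where $M_x(t)$ is attained. The curve $\gamma$ stays in the fiber, so
$$
c_0-U(x)\leq M_x(t)-U(x)\leq C\,\frac{\log t}{t}.
$$
Thus $\Omega(t)\to0$.

Assume now that $\|qa\|\geq cq^{-\kappa}$ for all $q\geq1$. For large $t$ choose $R$ so that $8\ell T=t$. Then $R^2$ is comparable to $t/\log t$, and Lemma \ref{dioph} gives $\ell D(R)\leq C\Psi_\kappa(t)$. Since $\kappa\geq1$, we also have $\mathcal E+e^{-\nu t}\leq C\Psi_\kappa(t)$. So \eqref{rec} becomes
$$
\Omega(t)\leq\frac14\Omega(t/2)+C\Psi_\kappa(t)\qquad\text{for }t\geq t_0 .
$$
Choose $C'\geq2C$ such that $\Omega\leq C'\Psi_\kappa$ on $[t_0/2,t_0]$. Since $\Psi_\kappa(t/2)\leq2\Psi_\kappa(t)$, induction on dyadic intervals shows that $\Omega\leq C'\Psi_\kappa$ on $[t_0,\infty)$. Proposition \ref{global} completes the proof.
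\end{proof}

\section{Proof of the failure of H\"older regularity}

We return to the general setting of \eqref{theta}. The counterexamples are envelopes. Lemma \ref{liouville} forces them to vanish on a minimal set in $E$. On the other hand, a function on $Y$ which is almost constant along the null directions of $\vartheta$ produces a subsolution which stays positive very close to $E$.

\begin{proposition}\label{envelope}
Let $K\subset Y$ be minimal. Let $\chi\geq0$ be a continuous function on $Y$ which vanishes at a point of $K$ and satisfies $A\omega_0+dd^c\chi\geq0$ for some $A>0$. Set
$$
u=\sup\{\psi:\ \psi\text{ is $\theta$-psh on $X$},\ \psi\leq\chi\}.
$$
Then $u$ is a bounded $\theta$-psh function and
\begin{equation}\label{density}
(\theta+dd^cu)^n\leq(\theta+A\omega_0+dd^c\chi)^n .
\end{equation}
Suppose moreover that $\varphi\in C(Y)$, $\lambda\in(0,1]$ and $\varepsilon>0$ satisfy
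\begin{equation}\label{test}
\varphi\leq\chi,\qquad\vartheta+\lambda\omega_0+dd^c\varphi\geq0,\qquad\max_K\varphi\geq\varepsilon .
\end{equation}
Put $t=\varepsilon/(2\lambda)$. Then there are $x,y\in X$ such that
\begin{equation}\label{jump}
C^{-1}e^{-t/2}\leq d(x,y)\leq Ce^{-t/2},\qquad u(x)-u(y)\geq\frac\varepsilon2-e^{-t},
\end{equation}
where $C$ depends only on $X$, $L$ and their metrics.
\end{proposition}
\begin{proof}
Since $\theta\geq0$ and $\chi\geq0$, we have $0\leq u\leq\chi$. The upper semicontinuous regularization of $u$ is $\theta$-psh and lies below the continuous function $\chi$, so it equals $u$.

We use two standard facts of Bedford--Taylor theory (see \cite{BT,GZbook}). First, by balayage, the measure $(\theta+dd^cu)^n$ vanishes on the open set $\{u<\chi\}$. Second, if $u_1\leq u_2$ are bounded psh functions, then $(dd^cu_1)^n\leq(dd^cu_2)^n$ on the set $\{u_1=u_2\}$. Both $u$ and $\chi$ are $(\theta+A\omega_0)$-psh. Therefore, on $\{u=\chi\}$,
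$$
(\theta+dd^cu)^n\leq(\theta+A\omega_0+dd^cu)^n\leq(\theta+A\omega_0+dd^c\chi)^n ,
$$
and \eqref{density} follows.

The function $u$ vanishes at a point of $K\subset E$. By Lemma \ref{liouville}, $u=0$ on $K$.

Assume \eqref{test}. The function $\varphi+\lambda\tau$ is $\vartheta$-psh on $X^*$, and $\lambda\tau\leq F$ because $0<\lambda\leq1$. Hence $\varphi+\lambda\tau-F$ extends to a $\theta$-psh function lying below $\chi$. It follows that
$$
u\geq\varphi+\lambda\tau-F .
$$
Let $y\in K\subset E$ be a point with $\varphi(y)\geq\varepsilon$, and let $x$ be a point of the fiber over $y$ with $\tau(x)=-t$. Then $u(y)=0$ and $u(x)\geq\varepsilon-\lambda t-e^{-t}$. This proves \eqref{jump}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(ii)]
We take $K=Y$ and fix $\alpha\in(2-2/p,2)$. Let $\chi$ be a large multiple of a function on $Y$ which equals $|z|^\alpha$ near $0$ and is smooth and positive outside $0$. Let $u$ be the envelope of Proposition \ref{envelope}.

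The right-hand side of \eqref{density} puts no mass on the fiber over $0$, because $\chi$ is bounded. Away from that fiber it is smooth, and near it its density is $O(|z|^{2(\alpha-2)})$, since $dd^c\chi$ is pulled back from a surface. As $2(2-\alpha)p<4$, the function $u$ solves \eqref{MA} with $f\in L^p$.

By assumption there are arbitrarily large $q$, and integers $m$, with $|qa-m|\leq C_0q^{-\kappa}$. Let $\T=\C/\Z[i]$, with its form $\omega_\T=dd^c(\pi|\zeta|^2)$ of mass one. Consider the surjective holomorphic map
$$
\Phi:Y\to\T,\qquad \Phi(z)=qz_1-mz_2=q(z_1-az_2)+(qa-m)z_2 .
$$
It has Lipschitz constant at most $Cq$, and
\begin{equation}\label{pullback}
\Phi^*\omega_\T\leq2q^2\vartheta+2|qa-m|^2\omega_0 .
\end{equation}
Let $\mathcal G$ be the Green function of $\T$, so that $dd^c\mathcal G=\delta_0-\omega_\T$. We normalize it so that $\mathcal G\leq2\log\dist(\cdot,0)$. With $\eta=2/\alpha-1>0$, put
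$$
\varphi=\frac1{2q^2}\max\big\{\mathcal G\circ\Phi+2\eta\log q,\ 0\big\}.
$$

We check \eqref{test} for large $q$. First,
$$
\varphi(z)\leq q^{-2}\log^+\big(Cq^{2/\alpha}\dist(z,0)\big)\leq C\dist(z,0)^\alpha
$$
with $C$ independent of $q$. So $\varphi\leq\chi$, provided the multiple defining $\chi$ is large enough. Next, $dd^c\varphi\geq-\frac1{2q^2}\Phi^*\omega_\T$. By \eqref{pullback} and the surjectivity of $\Phi$, the other two conditions hold with
$$
\lambda=C_0^2\,q^{-2-2\kappa},\qquad\varepsilon=\frac{\eta\log q}{2q^2}.
$$

Then $t=\varepsilon/(2\lambda)$ is a constant multiple of $q^{2\kappa}\log q$. Consequently $\Psi_\kappa(t)$ is comparable to $q^{-2}\log q$, that is to $\varepsilon$. By \eqref{jump} we obtain points with $d(x,y)\to0$ as $q\to\infty$ and
$$
u(x)-u(y)\geq c\,\Psi_\kappa(t)\geq c'\,\varpi_\kappa\big(d(x,y)\big).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
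For each $q_0$, the set of real numbers $a$ such that
\begin{equation}\label{liouv}
|qa-m|<\frac1q\qquad\text{and}\qquad\varpi\big(|qa-m|\big)<q^{-3}
\end{equation}
for some integers $q\geq q_0$ and $m$ is open and dense. By Baire's theorem we can fix an irrational $a$ for which \eqref{liouv} holds with arbitrarily large $q$.

Suppose first that $n=3$. Let $Y$ be the quotient of $\C\times\PP^1$ by
$$
(z,\xi)\mapsto(z+1,e^{2\pi ia}\xi),\qquad(z,\xi)\mapsto(z+i,\xi).
$$
This is the projectivization of a sum of two flat line bundles over an elliptic curve, so it is a projective surface. The form
$$
\vartheta=dd^c\log(1+|\xi|^2)
$$
is a smooth semipositive curvature form of the line bundle associated with the curve $\{\xi=\infty\}$. Choose any negative line bundle $L$ on $Y$. Then $\theta$ in \eqref{theta} is a semipositive curvature form of a line bundle on the projective threefold $X$. This bundle is big because $\int_X\theta^3>0$.

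The set $K=\{|\xi|=1\}$ is minimal. Indeed $\vartheta$ vanishes on the curves $z\mapsto(z,\xi_0)$, and for $|\xi_0|=1$ they are dense in $K$ because $a$ is irrational. Let $o\in K$ be the class of $(0,1)$.

Given $q,m$ as in \eqref{liouv}, put $\mu=|qa-m|>0$. The function
$$
\Theta=q\arg\xi-2\pi(qa-m)\re z
$$
is well defined modulo $2\pi$ on $Y\setminus\{\xi=0,\infty\}$. Fix a smooth function $\rho\geq0$ with compact support in $(-1,1)$ and $\rho(0)=1$, and set
$$
\varphi=\frac{c_1}{q^2}\,\rho(\log|\xi|)\,(1-\cos\Theta).
$$
In the local coordinates $z$ and $s=\log\xi$ we have
$$
|\varphi_{s\bar s}|\leq Cc_1,\qquad|\varphi_{s\bar z}|\leq Cc_1\frac\mu q,\qquad|\varphi_{z\bar z}|\leq Cc_1\frac{\mu^2}{q^2}.
$$
On the support of $\varphi$ we also have $i\,ds\wedge d\bar s\leq C\vartheta$ and $i\,dz\wedge d\bar z\leq C\omega_0$. So, for a small $c_1$ independent of $q$,
$$
\vartheta+\lambda\omega_0+dd^c\varphi\geq0\qquad\text{with }\lambda=\mu^2/q^2 .
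$$
Moreover $\max_K\varphi=\varepsilon$, where $\varepsilon=2c_1/q^2$.

The real second derivatives of $\varphi$ are bounded independently of $q$, and both $\varphi$ and its gradient vanish at $o$. Hence $\varphi\leq C\dist(\cdot,o)^2$. We can therefore fix a smooth function $\chi\geq0$ on $Y$, with $\chi(o)=0$, such that $\varphi\leq\chi$ for all these $q$.

Let $u$ be the corresponding envelope. By \eqref{density} it solves \eqref{MA} with $f\in L^\infty$. In \eqref{jump} we have $t=c_1/\mu^2\geq c_1q^2$. Thus for large $q$ there are points $x,y$ with
$$
d(x,y)\leq Ce^{-c_1/(2\mu^2)}\leq\mu,\qquad u(x)-u(y)\geq\frac{c_1}{2q^2}.
$$
By \eqref{liouv}, the quotient $(u(x)-u(y))/\varpi(d(x,y))$ is at least $c_1q/2$, and $q$ is arbitrarily large.

For $n>3$, replace $Y$ by $Y\times\PP^{n-3}$, add the Fubini--Study form to $\vartheta$, and replace $K$ by $K\times\{\text{point}\}$. The same argument applies to the pull-backs of $\varphi$ and $\chi$.
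\end{proof}

\section{Application: cones over abelian varieties}

When $\vartheta=0$ every direction in $Y$ is free of cost, so any two points can be joined by a segment of bounded length. The only loss left in \eqref{rec} comes from the logarithmic barrier.

\begin{proof}[Proof of Theorem \ref{th3}]
We are in the flat case with $Q=0$, so $D(R_0)=0$. In Proposition \ref{decay} take $R=R_0$, which makes $T$ a constant, and $\ell=\sqrt t$. For $t\geq t_0$, with $t_0$ large, we obtain
$$
\Omega(t)\leq\frac14\,\Omega\big(t-4T\sqrt t\big)+Ce^{-\beta\sqrt t}.
$$
Choose $c\in(0,\beta]$ such that $e^{4Tc}\leq2$. Since $\sqrt{t-4T\sqrt t}\geq\sqrt t-4T$, we have
$$
e^{-c\sqrt{t-4T\sqrt t}}\leq2e^{-c\sqrt t}.
$$
Let $C'\geq2C$ be such that $\Omega(t)\leq C'e^{-c\sqrt t}$ on $[0,t_0]$. Induction on the intervals $[t_0+j,t_0+j+1]$, $j\geq0$, extends this bound to all $t\geq0$. The theorem now follows from Proposition \ref{global}.
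\end{proof}

\end{document}
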